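# The Stroock–Varadhan Theorem for Systems of Stochastic Heat Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove uniqueness in law for the system
$$\partial_tu=\tfrac12\partial_x^2u+\sigma(t,x,u)\dot W$$
on the circle, where $u$ has finitely many components and $\dot W$ is space-time white noise. We assume that $\sigma\sigma^*$ is positive definite and continuous in $u$, with no restriction on the modulus of continuity. Uniqueness also holds for Borel covariances that are uniformly close to one not depending on $u$. The approach is to bound the diagonal of the Hessian in the backward Kolmogorov equation along an arbitrary Itô field, with a constant that does not involve the smoothness of $\sigma$.

## 1. Introduction

We study uniqueness in law for
$$\partial_tu=\tfrac12\partial_x^2u+f(t,x,u(t,x))+\sigma(t,x,u(t,x))\dot W,\qquad x\in\mathbb T=\mathbb R/\mathbb Z,\tag{1.1}$$
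where $u$ takes values in $\mathbb R^n$, $\sigma$ is an $n\times n$ matrix, and $\dot W$ consists of $n$ independent space-time white noises. For a finite-dimensional diffusion, Stroock and Varadhan [17] showed that continuity and positive definiteness of $a=\sigma\sigma^*$ determine the law. We show that the same hypotheses suffice for (1.1).

Parts of their theory were carried to Hilbert space by Cannarsa and Da Prato [5], Zambotti [19], and Athreya, Bass, Gordina and Perkins [2]. The summability conditions in those papers exclude multiplication operators. Bass and Perkins [3] removed this obstacle by using the Toeplitz structure of such operators. Their coefficient must be Hölder of order greater than $1/2$ in smooth averages of $u$, and so cannot depend on point values.

For point values and $n=1$, Mytnik and Perkins [16] proved pathwise uniqueness above the Hölder exponent $3/4$, and Li, Xiong and Yang [14] reached the endpoint. Below $3/4$, uniqueness in law can fail if $\sigma$ vanishes [15]. For nondegenerate $\sigma$, Han proved uniqueness in law above the exponent $2/3$ for systems [9], and then at every positive exponent for a single equation [10]. The case of Hölder systems is left open in [10].

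Passing from Hölder to continuous coefficients requires a different method. Each scale contributes an error of the size of the oscillation of $a$ at that scale, and for continuous $a$ these errors need not be summable. In finite dimensions, the Calderón–Zygmund inequality for Lebesgue measure supplies the missing cancellation. Here there is no common reference measure, because the quadratic variation of $u(t,\cdot)$ reveals the coefficient.

Our substitute uses several known ideas. Expansions around a Gaussian field appear in [10], to a finite order depending on the Hölder exponent. We expand to all orders and resum in the manner of multiscale cluster expansions; see [4], and [13] for renormalization group methods in SPDE. Closing a scale-critical estimate in a Carleson norm goes back to work such as Koch and Tataru [12]. In Section 7 we apply Itô's formula with the predicted remaining covariance as a state variable, as Alòs [1] does for stochastic volatility.

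We work only on the circle and with continuous initial data. We do not treat the line, boundary conditions, or the coefficients $\sigma(u(x+x_1),\dots,u(x+x_m))$ discussed in [3].

Section 2 states the results and Section 3 outlines the argument. Section 4 sets up the expansion. Sections 5 and 6 apply it to the effective coefficient and to second derivatives. Section 7 treats Itô fields, Section 8 proves the main estimate, and Section 9 deduces uniqueness.

## 2. Main results

A solution of (1.1) is a continuous adapted field, on some filtered probability space, that satisfies the mild form of the equation [18].

**Theorem 2.1.** *Let $\sigma$ and $f$ be Borel and locally bounded, and put $a=\sigma\sigma^*$. Suppose that $a^{-1}$ is locally bounded and that, for each $T$, the functions $a(t,x,\cdot)$, $t\le T$, $x\in\mathbb T$, are equicontinuous. Then for each $u_0\in C(\mathbb T;\mathbb R^n)$, any two solutions of (1.1) starting at $u_0$ have the same law. A solution exists if $\sigma$ and $\sigma^{-1}f$ are bounded.*

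In particular, uniqueness holds for every continuous $\sigma:\mathbb R^n\to GL_n(\mathbb R)$.

From now on $a_0(t,x)$ is a deterministic Borel field of symmetric matrices with $\Lambda^{-1}\le a_0\le\Lambda$.

**Theorem 2.2.** *There is $\varepsilon=\varepsilon(n,\Lambda)>0$ such that uniqueness in law holds for (1.1) with $f=0$ whenever $\sigma$ is Borel and $|a(t,x,z)-a_0(t,x)|\le\varepsilon$ everywhere.*

An *Itô field* is a solution of $\partial_tu=\frac12\partial_x^2u+A^{1/2}\dot W$, where $A$ is any progressively measurable field with $(2\Lambda)^{-1}\le A\le2\Lambda$. Both theorems follow from a stability estimate.

**Theorem 2.3.** *Let $b(t,x,z)$ be symmetric, smooth and compactly supported, with $|b|\le\varepsilon$. Let $u'$ solve (1.1) with $f=0$ and covariance $a'=a_0+b$, and let $u$ be an Itô field with the same initial value. For each $\mathbb R^n$-valued trigonometric polynomial $\mu$,*
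$$\big|Ee^{i\int\mu\cdot u_1}-Ee^{i\int\mu\cdot u_1'}\big|\le C(n,\Lambda,\mu)\Big(E\int_{[0,1]\times\mathbb T}|A(q)-a'(q,u(q))|^2dq\Big)^{1/2}.$$

The constant does not depend on the derivatives of $b$.

## 3. Overview of proof

Let $V$ solve the backward equation for $a'$. For $q=(t,x)$, let $H(q)$ be the second derivative of $V(t,\cdot)$ in the direction $\delta_x$. Formally, the difference in Theorem 2.3 equals $\frac12E\int(A-a'(u)):H$. We must therefore bound $H$ in $L^2$ along $u$.

Let $H_j(q)$ be the same derivative with $b$ switched off for a time $L^{-2j}$ after $t$. We show that, roughly, $H_j=(1+X_j)H_{j-1}$. The size of $X_j$ is the oscillation at scale $j$ of an effective coefficient, namely the mean of $b(u)$ under the true dynamics in a box of that scale.

The $X_j$ are not summable, but they have two other properties. Their squares satisfy a Carleson condition, because the effective coefficients nearly form a bounded martingale. Also, up to a quadratic error, each $X_j$ is a derivative in the direction of constant functions.

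The law of an Itô field is nearly invariant under small constant shifts at most scales. Hence the $X_j$ behave like martingale differences, and $\log(1+|H|)$ has small BMO norm. The John–Nirenberg inequality then gives the bound.

To keep all expansions finite, we carry them out in a lattice approximation, with constants independent of the mesh.

## 4. A lattice model and its expansion

### Notation

Points are $p=(t_p,x_p)$, with distance $|p-q|=|t_p-t_q|^{1/2}\vee|x_p-x_q|$. Balls $B(p,\rho)$ and Lipschitz constants refer to this distance. Put $\mathcal D=\partial_t-\frac12\partial_x^2$. We write $G$ for the heat kernel and for space-time convolution with it. A function is *caloric* if $\mathcal Dh=0$ and *backward caloric* if $\mathcal D^*h=0$. Matrices are estimated entry by entry.

Put $\alpha=10^{-4}$ and $r=1+\alpha/4n$. Fix $\bar r$ large enough for the uses of Hölder's inequality below, which pass between the exponents $1,\sqrt r,r,r^2,r^3$. Then choose, in order, a large $M$, a large integer $L$, and a small $\varepsilon$. Constants $C$ depend on $n,\Lambda,M$. Constants $C_L$ may also depend on $L$.

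Let $\rho_k=L^{-k}$. A *cell* of level $k$ is a set $Q=[t,t+\rho_k^2)\times[x,x+\rho_k)$. Write $c_Q=(t_Q,x_Q)=(t,x)$, $\rho_Q=\rho_k$, and
$$Q^\circ=B(c_Q,4\rho_Q),\qquad Q^*=B(c_Q,M\rho_Q).$$
The *grid at $c$* consists of the level $k$ cells with corners in $c+\rho_k^2\mathbb Z\times\rho_k\mathbb Z$, for all $k$.

Let $P_k$ be convolution on $\mathbb R^n$ with the Poisson kernel of height $\rho_k^{1/2}$. For $f\ge0$ and $k\le j$,
$$P_kf(z')\le C(1+\rho_k^{-1/2}|z-z'|)^{n+1}P_kf(z),\qquad P_kP_jf\le CP_kf.$$
If $\mathsf g$ is a centered Gaussian vector with covariance comparable to $\rho_k$, then
$$\|P_jf(z+\mathsf g)\|_{r^3}\le CL^{\alpha(j-k)}P_kf(z).\tag{4.1}$$
By Minkowski's inequality it suffices to check (4.1) for a point mass, where it is a direct computation.

### Gaussian tools

Let $\eta=a_0^{1/2}\dot W$, $I(f)=\int a_0^{-1}f\cdot\eta$, and $\mathcal E(f)=\exp(I(f)-\frac12EI(f)^2)$. The Cameron–Martin formula reads $EX(\eta+f)=E[X\mathcal E(f)]$.

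A random variable is *blind* in an open set $O$ if it is a function of the integrals $\int\mu\cdot\eta$ with $\mu\in L^2$ backward caloric in $O$. Equivalently, it is invariant under shifts in the $L^2$ closure $\mathcal N(O)$ of $\mathcal DC_c^\infty(O)$. The noise outside $O$ and the values of $G\eta$ outside $O$ are blind in $O$.

Suppose $f$ is supported in $B(p,\rho/4)\cap\{t\ge t_0\}$. Let $\chi$ be a standard cutoff, equal to $1$ on $B(p,\rho/2)$ and supported in $B(p,\rho)$. Then
$$\mathcal D(\chi Gf)=f-T_\chi f,\qquad |T_\chi f|\le C\|f\|_1\rho^{-5}(t-t_0)^+,\tag{4.2}$$
and $T_\chi f$ vanishes on $B(p,\rho/2)$. Thus $\int\mu f=\int\mu T_\chi f$ if $\mu$ is backward caloric in $B(p,\rho)\cap\{t>t_0\}$. The same holds for other fixed ratios of the radii.

For a linear contraction $T$, define $\Gamma(T)$ by $\Gamma(T)\mathcal E(f)=\mathcal E(Tf)$. If $X$ is invariant under all shifts $f-Tf$, then
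$$E[Xw]=E[X\,\Gamma(T)w]\tag{4.3}$$
for functions $w$ of the $I(f)$, $f\in\operatorname{dom}T$. This is clear for $w=\mathcal E(f)$ and extends by density. Nelson's hypercontractive inequality [11, Chapter 5] gives, for small $\|T\|$,
$$\|\Gamma(T)w\|_{\bar r}\le\|w\|_{\sqrt r},\qquad\|\Gamma(T)w-Ew\|_{\bar r}\le C\|T\|\,\|w\|_{\sqrt r}.\tag{4.4}$$

Call a probability density $Z$ *sub-Gaussian* if $E[Ze^{I(f)}]\le e^{EI(f)^2}$ for all $f$.

**Lemma 4.1.** *Let $B_1\subset B$ be concentric balls whose radii have a small ratio $\lambda$. Let $\eta_1=\eta1_{B_1}$, let $\eta'$ be an independent copy of $\eta_1$, and let $g=G(\eta-\eta_1)|_{B_1}$. There is a function $\Upsilon\ge0$ of $\eta1_B$ and $\eta'$, blind in $B_1$ as a function of $\eta'$, such that*
$$E[F(g,\eta_1)X]=E[F(g,\eta')\Upsilon X]$$
*for bounded $F$ and for $X$ blind in $B$. Moreover $\|\Upsilon-1\|_{\bar r}\le C\lambda^{3/2}$. There is also a function of $\eta1_B$, of $L^{\bar r}$ norm at most $C$, that bounds $E'[Z(\eta')\Upsilon]$ for all sub-Gaussian $Z$.*

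*Proof.* Let $T=T_\chi$ for a cutoff adapted to $B$. On $L^2(B_1)$ it has Hilbert–Schmidt norm at most $C\lambda^{3/2}$, and its kernel is backward caloric in the $B_1$ variable. Put $\Delta=\eta'-\eta_1$ and $\Upsilon=\mathcal E(T\Delta)$.

Under $\Upsilon\,dP$, the noise $\eta+\Delta-T\Delta$ has the original law of $\eta$. This change of noise preserves $X$. It also preserves $g$, since $GT\Delta=(1-\chi)G\Delta$. The identity follows.

Next, $\log\Upsilon$ is a Gaussian quadratic form of $L^2$ norm at most $C\lambda^{3/2}$, which gives the bound on $\Upsilon-1$. Finally,
$$E'[Z\Upsilon]\le\exp\big(C\|T^*a_0^{-1}\eta\|_{L^2}^2-I(T\eta_1)\big),$$
and the exponent is a quadratic form of the same small size. ∎

### The model

Let $b(p,\cdot)$ be smooth with bounded derivatives, let $|b|\le\varepsilon$, and let $b=0$ unless $0\le t_p<1$. No regularity in $p$ is needed until Section 9. Choose $K$ with $L^2\rho_K^{1/2}\|\nabla_zb\|_\infty\le\varepsilon$.

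The *sites* are the points of $\rho_K^2\mathbb Z\times\rho_K\mathbb Z$. We order them by time, breaking ties by a fixed rule. Put $\nu=\rho_K^3$.

For a site $p$, let $\iota_p$ be the uniform probability density on the level $K+1$ cell with corner $p$. Let $\zeta_p\in\mathbb R^n$ be the Gaussian coordinate of $\eta$ along $\iota_p$, so that $\eta-\zeta_p\iota_p$ is independent of $\zeta_p$. Its density $\gamma$ has covariance comparable to $\rho_{K+1}^3$. Let $\varphi$ be a fixed smooth, even, compactly supported probability density, scaled to radius $\rho_{K+1}^{3/2}$. Define
$$w_p^{(d)}=\tfrac12\nu\,\nabla^d\varphi(\zeta_p)/\gamma(\zeta_p)\quad(d=0,1,2),\qquad w_p=w_p^{(2)}.$$
Then $|w_p^{(d)}|\le C\nu\rho_{K+1}^{-3d/2}$, and $w_p^{(d)}$ has no chaos component of order less than $d$.

Given a field $u=v+G\eta$, with $v$ deterministic and $\eta$ restricted to some region, and given a set $U$, put
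$$\xi_p=b(p,u(p)):w_p,\qquad Z_U=\prod_{p\in U}(1+\xi_p).$$
We have $|\xi_p|\le C_L\varepsilon\le1$, and $u(p')$ does not depend on $\zeta_p$ when $p'\le p$. Integrating in reverse order shows that $Z_U$ is a probability density. It is sub-Gaussian, because each factor is even in $\zeta_p$ and at most $2$.

For a site $p$ in a cell $Q$, define
$$F_{Q,p}=b(p,u(p))\,Z_{\{p'\in Q:\,p'<p\}}.$$
Then $Z_Q-1=\sum_{p\in Q}F_{Q,p}:w_p$. We write $F_{Q,p}(v)$ when $u=v+G(\eta1_{Q^\circ})$, and $D_h$ for the derivative in $v$ along $h$. For functions of $\eta1_{Q^\circ}$, put
$$\|F\|_Q=\sup\{|E[FX]|:X\text{ blind in }Q^\circ,\ \|X\|_{r/(r-1)}\le1\}.$$
Finally, $\operatorname{av}_{p\in Q}=\nu\rho_Q^{-3}\sum_{p\in Q}$.

### Families of cells

We expand $Z=\sum_S\prod_{p\in S}\xi_p$ in two settings. Each has a distinguished point $o$.

- **(A)** $S$ lies in a cell $Q$ of level $k\le K$. We use the grid at $c_Q$, and $o$ is the last point of $S$.
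- **(B)** $o=q$ is given, and we use the grid at $q$. Put $\tau_l=t_q+\rho_l^2$ and $U_l=[t_q,\tau_l)\times[x_q-\rho_l,x_q+\rho_l)$. The set $S$ lies in $U_{k+1}\cap\{t\ge\tau_j\}$, where $k<j<K$.

Two cells of level $l$ are *neighbors* if their distance is at most $100M\rho_l$. A cell of level $l>k$ is *isolated* if it meets $S$ and none of its neighbors does. In (B) we also require it to begin after time $t_q+(200M\rho_l)^2$.

The maximal isolated cells cover $S$. They form its *family* $\mathcal X$, and we call them *members*. Let $m$ be their number. Distinct members $J,J'$ are at distance at least $100M(\rho_J\vee\rho_{J'})$.

Any set that lies in the union of the members and meets each of them has the same family. Indeed, the isolation of a member and of its ancestors is unaffected by the position of points inside the members. The sets with family $\mathcal X$ therefore contribute
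$$\prod_{J\in\mathcal X}(Z_J-1)=\sum_{(p_J)}\ \prod_{J\in\mathcal X}F_{J,p_J}:w_{p_J}.\tag{4.5}$$
We call the sites $p_J\in J$ *roots* and order the members by their roots. A prime on a product or sum omits the last member. Let $r_J$ be the distance from $p_J$ to the nearest later root. In (B), let $\delta$ be the distance from $q$ to the members.

A *group* of level $l>k$ is a connected component, for the neighbor relation, of the set of level $l$ cells that contain a member. In (B), for this definition only, the level $j+1$ cell with corner $q$ counts as an additional, earliest member. The groups form a forest whose leaves are the members. Let $|\mathcal X|$ be the number of groups not containing $o$, and $l(\mathcal X)$ the number containing $o$.

**Lemma 4.2.**

(a) *For given $o$, $m$, $|\mathcal X|$ and $l=l(\mathcal X)$, there are at most $C_L^mC^l(CL^2)^{|\mathcal X|}$ families. In (A), if $o$ is not fixed, there are at most $C_L^m(CL^2)^{|\mathcal X|+l}$.*

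(b) *In (A), $\prod'(\rho_J/r_J)^3\le C_L^mL^{-3|\mathcal X|}$. In (B), the same bound holds for $(\rho_{\rm last}/\delta)^3\prod'(\rho_J/r_J)^3$.*

(c) *We have $|p_J-o|\le C_L^mL^{|\mathcal X|}\rho_J$. For members $J,J'$ at distance $d$, we have $d^2\le C_L^mL^{|\mathcal X|+l}\rho_J\rho_{J'}$ in (A), and $(d\wedge\delta)^2\le C_L^mL^{|\mathcal X|}\rho_J\rho_{J'}$ in (B).*

(d) *In (A), if $m\ge2$, then $\min_Jr_J\le C_L\min_J\rho_J$.*

*Proof.* (a) Suppose a group with $s$ cells has $e$ children, with $s'$ cells in total. Put $\Delta=(s'-s)+(e-1)$. The sum of $\Delta$ over the forest is at most $2m+2$.

A child with $s_1$ cells meets at most $4+s_1/2$ parent cells. To see this, traverse a spanning tree and note that sixteen consecutive cells meet at most four parents when $L$ is large. It follows that $s'\le8+8\Delta$. So if $\Delta\ge1$, there are at most $C_L^\Delta$ choices for the children.

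If $\Delta=0$, there is one child, with at most eight cells. There are three cases.

- If it contains the fixed point $o$, there are at most $C$ choices.
- If $s\ge2$, it straddles a line of the parent grid, which leaves at most $CL^2$ choices.
- Otherwise we are in (B), and the parent failed the time condition for isolation. Either the child is a member, which happens at most $m$ times, or it also fails that condition, which leaves at most $CL$ choices.

The number of forests labelled by the values of $\Delta$ is at most $C^{m+|\mathcal X|+l}$. This proves (a).

(b) The last member of a group of level $l$ has $r_J\ge\rho_l$, unless it is last overall. So $J$ is last in at most $1+\log_L(r_J/\rho_J)$ groups, which proves the claim in (A). In (B) there are $|\mathcal X|+j+1-k$ groups. The last member belongs to $\log_L(\rho_k/\rho_{\rm last})$ of them, and $q$ is alone in at most $2+\log_L(\delta/\rho_{j+1})$. Add these counts.

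(c) A group of level $l$ has diameter at most $Cm\rho_l$. Count the groups containing $J$ or $J'$ at the levels where this is smaller than the distance in question.

(d) Either a member has level $k+1$, or its parent is not isolated. In both cases another member lies within distance $C_L\rho_J$. ∎

The proof did not use that $S$ consists of sites. In upper bounds we may therefore sum over the families of arbitrary finite sets. This collection is invariant under translation and scaling.

For a member $J$, let $v_J=u-G(\eta1_{J^\circ})$. In (B), put
$$\varrho_J=(t_J-t_q)^{1/2},\qquad\|h\|_{\mathcal X}^2=\sum_J\varrho_J^{-1}\sup_{B(c_J,\varrho_J/2)}|h|^2.\tag{4.6}$$

**Lemma 4.3.** *Fix a family and its roots. Let $F_J=F_{J,p_J}$, except at no more than two* marked *members, where $F_J$ is a derivative of $F_{J,p_J}$. Put $\Pi=\prod F_J\prod'w_{p_J}^{(d_J)}$. There is a random variable $R$, linear in each $F_J$, with*
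$$|R|\le W\varepsilon^{\#\rm unmarked}\prod_{\rm marked}\|F_J(v_J)\|_J,\qquad\|W\|_{\bar r}\le C^m\prod{}'\nu r_J^{-3d_J/2},$$
*such that $E[\Pi X]=E[RX]$ for the following $X$.*

*In (A), $X$ is blind in $B(c_Q,3\rho_k/2)$.*

*In (B), $X$ is a function of variables blind in $B(q,2\rho_{k+1})\cap\{t>t_q+\rho_j^2/2\}$ and of the noise in $B(q,\delta/100)$. Here $R$ depends on the latter noise only through the $v_J$. Moreover, if $h_1,\dots,h_d$, $d\le5$, are caloric after $t_q$, the same conclusions hold for $D_{h_1}\cdots D_{h_d}\Pi$, with the bound multiplied by $\prod\|h_i\|_{\mathcal X}$.*

*Proof.* Let $O$ be the union of the half-balls $B_J=B(p_J,r_J/10)\cap\{t>t_{p_J}\}$, for $J$ not last, and the sets $B(c_J,2M\rho_J)\cap\{t>t_{p_J}\}$. In (B), add the part of $B(q,\delta/50)$ later than the first root. Obtain $O'$ from $O$ by removing the balls $J^*$ and, in (B), the ball $B(q,\delta/100)$. We claim that, for $\mu$ backward caloric in $O$,
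$$\sum{}'r_J^3\Big|\int\mu\,\iota_{p_J}\Big|^2\le C\int_{O'}|\mu|^2.\tag{4.7}$$

By (4.2), the term of index $J$ is at most $C\int_{B_J}r_J^{-2}(t-t_{p_J})|\mu|^2$. If $B_J$ meets $B_{J'}$ and $J'$ is earlier, then $r_{J'}\le r_J/9$, and $t-t_{p_J}\le r_{J'}^2$ on the intersection. Thus $\sum'1_{B_J}r_J^{-2}(t-t_{p_J})\le C$. This gives (4.7) with $O$ in place of $O'$.

No half-ball meets $J^*$ for a later member $J$. Hence $O\cap J^*$ lies after $t_{p_J}$, and (4.2) bounds the integral over this set by the integral over the surrounding annulus. The ball around $q$ is handled in the same way. This proves (4.7).

By the Riesz representation theorem, there is a linear map $T$ into $L^2(O')$, defined on the sums $f=\sum'\iota_{p_J}e_J$, with
$$f-Tf\in\mathcal N(O),\qquad\|Tf\|_2^2\le C\sum{}'r_J^{-3}|e_J|^2.$$
The shifts $f-Tf$ change neither $X$ nor any $F_J$. By (4.3) we may replace $\prod'w$ with $W_0=\Gamma(T)\prod'w$.

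Factor $T$ into multiplication of each $e_J$ by $C(\rho_{K+1}/r_J)^{3/2}\le1$, followed by a map of small norm. Then (4.4) gives $\|W_0\|_{\bar r}\le\prod'C\nu r_J^{-3d_J/2}$.

Now every factor other than $F_J$ is blind in $J^*$. Apply Lemma 4.1 to each pair $J^\circ\subset J^*$ to obtain
$$R=W_0\prod_JE'[F_J(v_J,\eta')\Upsilon_J].$$
The factor of index $J$ is bounded by $\varepsilon$, or by $\|F_J(v_J)\|_J$ if $J$ is marked, times a function of $\eta1_{J^*}$ with $L^{\bar r}$ norm at most $C$. These functions and $W_0$ are independent, so the stated bound follows.

For the last assertion, take $\chi=1-\prod(1-\chi_J)$, where $\chi_J$ equals $1$ on $B(c_J,\varrho_J/4)$ and is supported in $B(c_J,\varrho_J/3)$. Shifting $\eta$ by $f_i=\mathcal D(\chi h_i)$ leaves $X$ unchanged and acts on $\Pi$ as a shift of $v$ by $h_i$. So the derivatives may be replaced by the Wick product of the $I(f_i)$. We have $\|f_i\|_2\le C^m\|h_i\|_{\mathcal X}$, and $f_i$ vanishes on all the removed balls. Extend $T$ by $Tf_i=f_i$ and repeat the argument. ∎

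## 5. The effective coefficient

For a cell $Q$, put
$$[h]_Q=\rho_Q^{1/2}\operatorname{Lip}(h;Q),\qquad|h|_Q=\rho_Q^{-1/2}\sup_Q|h|+[h]_Q.$$
We regard a unit vector $e$ as a constant function and write $\operatorname{div}Y=\sum_eD_eY_e$, the sum being over a basis. For scalar $\phi$, define
$$\mathcal C_\phi=D_{\phi e}^2-D_eD_{\phi^2e}.$$
This operator measures how far a second derivative is from being a divergence. It is unchanged when a constant is added to $\phi$.

Apply Leibniz's rule to $\mathcal C_\phi\prod F_J$. It gives terms containing one factor $\mathcal C_\phi F_J$, and cross terms with first derivatives of two factors $F_J,F_{J'}$. Subtracting a constant from $\phi$ for each pair, we see that the norms $|\cdot|_J$ and $|\cdot|_{J'}$ of the two directions have product at most
$$C(\rho_J\rho_{J'})^{-1/2}\big(\operatorname{osc}_{J\cup J'}\phi+\rho_J\operatorname{Lip}(\phi;J)+\rho_{J'}\operatorname{Lip}(\phi;J')\big)^2.\tag{5.1}$$

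Define
$$N_{Q,p}(v)=\sup_{|h|_Q\le1}\|D_hF_{Q,p}(v)\|_Q^2+\sqrt\varepsilon\sup_{e,\,[\phi]_Q\le1}\|\mathcal C_\phi F_{Q,p}(v)\|_Q,$$
$$\beta_{Q,p}(z)=\sup_v\ e^{-[v]_Q}\big(1+\rho_Q^{-1/2}|v(c_Q)-z|\big)^{-n-1}N_{Q,p}(v).$$
For $1\le k\le K+1$, let $\beta_k(c,z)=\operatorname{av}_{p\in Q}\beta_{Q,p}(z)$, where $Q$ is the level $k$ cell with corner $c$. Put $\beta_k=0$ for larger $k$.

For nonnegative sequences we use the Carleson norm
$$\|\beta\|_{\mathcal C}=\sup_{k\ge1,\,c,\,z}\ \sum_{j\ge k}\rho_k^{-3}\int_{B(c,\rho_k)}P_k\beta_j(c',z)\,dc'.$$
For $l\ge0$ and bounded $(t,x)$, the sequence $P_k\beta_{k+l}(c+(\rho_k^2t,\rho_kx),z)$ has norm at most $C\|\beta\|_{\mathcal C}$.

Let $J$ have level $j\ge k$. Suppose $g$ is generated by noise outside $J^\circ$, and $g(c_J)$ has covariance comparable to $\rho_k$. Then $[g]_J$ has uniform Gaussian tails. Since $\beta_{J,p}\le CP_j\beta_{J,p}$, (4.1) gives
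$$\|N_{J,p}(v+g)\|_{r^2}\le CL^{\alpha(j-k)}e^{[v]_J}P_k\beta_{J,p}(v(c_J)).\tag{5.2}$$

**Theorem 5.1.** *We have $\|\beta\|_{\mathcal C}\le C\varepsilon^2$ and $\operatorname{av}_{p\in Q}\sup_vN_{Q,p}(v)\le C\varepsilon^2$.*

*Proof.* At level $K+1$ we have $F_{Q,p}=b(p,u(p))$, and the second bound holds by the choice of $K$.

Fix $Q$ of level $k\le K$ and a site $p\in Q$. Write $\rho=\rho_k$. Let $Q'$ be the subcell of level $k+1$ containing $p$; primes refer to $(Q',p)$. By (4.5),
$$F_{Q,p}=F'+\sum\Pi,\tag{5.3}$$
where the sum is over families with $m\ge2$ and over roots with last root $p$.

Put $g=G(\eta1_{Q^\circ\setminus Q'^\circ})$. The *effective coefficient* is $b_{Q,p}(v)=EF_{Q,p}(v)$. It is bounded by $\varepsilon$, because $Z$ is a probability density. Let $\bar b(v)$ and $d(v)^2$ be the mean and variance of $b_{Q',p}(v+g)$.

*Step 1: the first term of (5.3).* Let $\chi$ be a cutoff equal to $1$ on $B(c_Q,2\rho)$ and supported in $Q^\circ$. Shifting the noise by $\mathcal D(\chi e)$ adds a constant to the field on $Q$. Hence, when testing against variables blind in $Q^\circ$,
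$$\rho^{1/2}D_e\text{ may be replaced by multiplication by }I(\rho^{1/2}\mathcal D(\chi e)).\tag{5.4}$$
This Gaussian variable has bounded variance. In particular, $\rho^{1/2}|D_e\bar b|\le Cd$.

Let $|h|_Q\le1$. Then $|h-h(p)|_{Q'}\le CL^{-1/2}$. For the constant part of $h$, apply Lemma 4.1 to $Q'^\circ\subset B(c_{Q'},\rho)$. It replaces $D_eF'$ by
$$D_eb_{Q',p}(v+g)+E'[D_eF'\,(\Upsilon-1)].$$
Use (5.4) on the first term, after subtracting $\bar b(v)$. In the second term, the loss $|\rho^{1/2}e|_{Q'}=L^{1/2}$ is outweighed by $\|\Upsilon-1\|_{\bar r}\le CL^{-3/2}$.

Also $[\phi]_{Q'}\le L^{-1/2}[\phi]_Q$. Thus $F'$ contributes at most $Cd^2+CL^{-1}\|N'(v+g)\|_{r^2}$ to $N_{Q,p}$.

*Step 2: the other terms.* Put $\pi_{\mathcal X}=C_L^m\varepsilon^{m-1}L^{-3|\mathcal X|}$. Let $n_J=\|N_{J,p}(v_J)\|_{r^2}$ for the last member, and let $n_J$ be the average of this quantity over roots for the others. Define
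$$\mathsf s=\sum_{\mathcal X}\pi_{\mathcal X}L^{|\mathcal X|/2}\sum_Jn_J^{1/2},\qquad\mathsf t=\varepsilon^{-1/2}\sum_{\mathcal X}\pi_{\mathcal X}L^{(|\mathcal X|+l(\mathcal X))/2}\sum_Jn_J.$$
Lemma 4.2(a) gives $\sum m\pi_{\mathcal X}L^{(|\mathcal X|-l)/2}\le1$. Hence $\mathsf s^2\le\mathsf t$ by Cauchy–Schwarz.

We use Lemmas 4.2 and 4.3 throughout. If $[\phi]_Q\le1$, then (5.1) is at most $C\operatorname{dist}(J,J')(\rho_J\rho_{J'})^{-1/2}$. Hence
$$\sqrt\varepsilon\sum\|\mathcal C_\phi\Pi\|_Q\le\mathsf t.$$
If $|h|_Q\le1$ and $h(p)=0$, then $|h|_J\le C_L^mL^{|\mathcal X|/2}$. Hence $\sum\|D_h\Pi\|_Q\le\mathsf s$.

For constant directions, let $J_*$ minimize $r_J$, with minimum $r_*$ and root $p_*$. Write $\Pi=w_{p_*}\Pi_*$ and $\phi=G\iota_{p_*}$. The function $\phi$ vanishes at the sites on which $F_{J_*}$ depends, so we set it equal to zero on $J_*$. By Lemma 4.2(d), every member satisfies
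$$|1|_J\le C_Lr_*^{-1/2},\qquad|\phi|_J\le C_Lr_*^{-3/2},\qquad|\phi^2|_J\le C_Lr_*^{-5/2}.\tag{5.5}$$

Let $f=T_\chi\iota_{p_*}$, where now $\chi$ varies between the radii $7\rho/4$ and $2\rho$. Then $\|f\|_2\le C\rho^{-3/2}$. Gaussian integration by parts along $(\iota_{p_*}-f)e$ gives, entry by entry,
$$E[\Pi X]=-E\big[w_{p_*}^{(1)}\big(D_{\phi e}\Pi_*+I(fe)\Pi_*\big)X\big]$$
for $X$ blind in $Q^\circ$. Apply $\rho^{1/2}D_{e'}$ to this identity. Use (5.4) on the first term and differentiate the second directly. By (5.5), both recover the factor $\nu r_*^{-3}$ with one marked member. Therefore $\sum\|\rho^{1/2}D_{e'}\Pi\|_Q\le\mathsf s$, and
$$N_{Q,p}(v)\le Cd(v)^2+CL^{-1}\|N'(v+g)\|_{r^2}+C\mathsf t(v).\tag{5.6}$$

Taking $X=1$ also gives $|\sum E\Pi|\le\mathsf s$. A second integration by parts writes $E\Pi$ as a linear combination of terms $E[w_{p_*}^{(0)}D_{\phi e}^2\Pi_*]$. Insert $D_{\phi e}^2=D_eD_{\phi^2e}+\mathcal C_\phi$ and use (5.5). We obtain
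$$b_{Q,p}-\bar b=\operatorname{div}Y+Y',\qquad|b_{Q,p}-\bar b|^2+\rho^{-1}|Y|^2+\varepsilon|Y'|\le C\mathsf t.\tag{5.7}$$

*Step 3: a recursion for $\beta$.* Averaging over $p\in Q$ gives each family the additional factor $L^{-3l(\mathcal X)}$. By Lemma 4.2(a), the total weight in $\operatorname{av}_p\mathsf t$ is at most $C_L\sqrt\varepsilon$. Since $d\le\varepsilon$, the second assertion of the theorem follows from (5.6) by downward induction on $k$.

For every member we have $[v]_J\le L^{-1/2}[v]_Q$ and $|v(c_J)-v(c_Q)|\le\rho^{1/2}[v]_Q$. Thus (5.2) gives $\mathsf t(v)\le e^{[v]_Q}\mathcal T_{Q,p}(v(c_Q))$. Here $\mathcal T_{Q,p}$ is obtained from $\mathsf t$ by replacing each $n_J$ with $CL^{\alpha(|\mathcal X|+l)}P_k\beta_{J,p_J}$, averaged in the same way. Minkowski's inequality yields
$$\|\operatorname{av}\mathcal T\|_{\mathcal C}\le C_L\sqrt\varepsilon\,\|\beta\|_{\mathcal C}.\tag{5.8}$$

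Interpolating between $v$ and the constant function $v(c_{Q'})$ gives
$$|d(v)-d(v(c_{Q'}))|^2\le CL^{-1/2}e^{[v]_Q}P_k\beta'(v(c_Q)).\tag{5.9}$$
For constants $z$ we also have $d(z)^2\le CP_kd^2(z)$. Indeed, write the variance using two independent copies of $g$, and shift both as in (5.4) by a constant $y$. The average of the Cameron–Martin densities over $|y|\le\rho^{1/2}$ is bounded below, by Jensen's inequality.

Hence (5.6) implies
$$\beta_{Q,p}\le CP_kd^2+CL^{-1/2}P_k\beta'+C\mathcal T_{Q,p}.\tag{5.10}$$

*Step 4: the variances are summable.* Fix a cell $Q_0$ of level $k_0$, a site $p\in Q_0$, and $z\in\mathbb R^n$. Let $Q_k$ be the subcell of level $k$ containing $p$, and index the objects above by $k$. Let $\mathbf z$ be independent of $\eta$, with law $P_{k_0}(z,\cdot)$. Put
$$v_k=\mathbf z+G(\eta1_{Q_0^\circ\setminus Q_k^\circ}),\qquad B_k=b_{Q_k,p}(v_k).$$
With all functions evaluated at $v_k$,
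$$Ed_k^2=E|B_{k+1}|^2-E|B_k|^2+2E[\bar b_k:(B_k-\bar b_k)]+E|B_k-\bar b_k|^2.$$

Insert (5.7) and integrate by parts in $\mathbf z$. The logarithmic derivative of its density is at most $C\rho_{k_0}^{-1/2}$, so
$$|E[\bar b_k:\operatorname{div}Y]|\le CE\big[(\rho_k^{-1/2}d_k+\rho_{k_0}^{-1/2}\varepsilon)|Y|\big].$$
It follows that
$$\tfrac12Ed_k^2\le E|B_{k+1}|^2-E|B_k|^2+C\varepsilon^2L^{k_0-k}+CE\mathsf t_k.$$

Sum over $k$. The variables $[v_k]_{Q_k}$ have uniform Gaussian tails, and the density of $v_k$ at a point of $Q_k$ is comparable to that of $\mathbf z$. With (5.9), this gives
$$\sum_{k\ge k_0}P_{k_0}d_k^2(z)\le C\varepsilon^2+C\sum_{k\ge k_0}P_{k_0}\big(L^{-1/2}\beta_{Q_{k+1},p}+\mathcal T_{Q_k,p}\big)(z).$$

Average over $p$, and then over the corner of $Q_0$ in a ball of radius $3\rho_{k_0}$. By (5.8) and (5.10),
$$\|\beta\|_{\mathcal C}\le C\varepsilon^2+(CL^{-1/2}+C_L\sqrt\varepsilon)\|\beta\|_{\mathcal C}.$$
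The norm is finite because the lattice is finite and $b$ is smooth. We can therefore absorb the last term. ∎

## 6. A second derivative estimate

Fix a trigonometric polynomial $\mu$ and a phase $\vartheta$, and put
$$\Phi=\varepsilon(1+\|\mu\|_\infty)^{-7}\cos\Big(\vartheta+\int\mu\cdot u_6\Big).$$
For $q$ with $0\le t_q<1$, take $u=v+g$ with $g=G(\eta1_{t>t_q})$. Let $\phi=G(\cdot-q)$ and define symmetric matrices by
$$H^\tau(q,v)[e,e]=D_{\phi e}^2E[\Phi Z_{\{t\ge\tau\}}],\qquad H_j=H^{\tau_j}\quad(0\le j<K).$$
By convention $H_{-1}=1$.

We shall expand $H_j$ over objects $\mathfrak c$ called *chains*. A chain has levels $-1\le i(\mathfrak c)<j(\mathfrak c)$, a size $|\mathfrak c|\ge j-i$, a weight $\pi_{\mathfrak c}$, and $m$ members $J$ at fixed positions relative to $q$. The members lie in $U_{i+1}\cap\{t\ge\tau_j\}$ and have levels $k_J\le i+|\mathfrak c|+1$.

Define $j_J$ by $\rho_{j_J}\le\varrho_J<\rho_{j_J-1}$, and put
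$$\mathfrak b_{\mathfrak c}=\varepsilon^2\wedge\sum_Je^{[v]_J}P_{j_J}\beta_{k_J}(c_J,v(c_J)).\tag{6.1}$$
Define $\|h\|_{\mathfrak c}$ by (4.6), adding $\sup|h(6,\cdot)|$ when $i=-1$. Write $X\prec B$ if
$$|D_{h_1}\cdots D_{h_d}X|\le B\prod\|h_l\|_{\mathfrak c}$$
for $0\le d\le5$ and all $h_l$ caloric after $t_q$.

**Theorem 6.1.** *For $0\le j<K$,*
$$H_j=\sum_{j(\mathfrak c)\le j}X_{\mathfrak c}(q,v)H_{i(\mathfrak c)},\qquad\sum_{j(\mathfrak c)=j}\pi_{\mathfrak c}2^mL^{|\mathfrak c|/10}\le C_L,\tag{6.2}$$
*where $X_{\mathfrak c}\prec\pi_{\mathfrak c}\varepsilon$. If $i=i(\mathfrak c)\ge0$, then $X_{\mathfrak c}=\operatorname{div}Y_{\mathfrak c}+X'_{\mathfrak c}$ with*
$$X_{\mathfrak c}\prec\pi_{\mathfrak c}\mathfrak b_{\mathfrak c}^{1/2},\qquad\rho_i^{-1/2}Y_{\mathfrak c}\prec\pi_{\mathfrak c}\mathfrak b_{\mathfrak c}^{1/2},\qquad X'_{\mathfrak c}\prec\pi_{\mathfrak c}\mathfrak b_{\mathfrak c}/\varepsilon.\tag{6.3}$$
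*These are smooth functions of finitely many values of $v$, with bounded derivatives.*

*Proof. Step 1: gaps.* Write $Z_j=Z_{\{t\ge\tau_j\}}$, so that $Z_0=Z_{-1}=1$. Say that $S$ has a *gap* at $i$ if all its points earlier than $\tau_i$ lie in $U_{i+1}$. There is always a gap at $-1$.

Sort the sets $S\subset\{t\ge\tau_j\}$ by their largest gap $i<j$. By (4.5),
$$Z_j-Z_{j-1}=\sum_{i\le j-2}Z_i\sum_{\mathcal X}\sum_{\rm roots}w_p:\Pi.\tag{6.4}$$
Here $p$ is the last root, and $\mathcal X$ runs over the families of setting (B), with $k=i$, that have no gap in $(i,j)$. This condition depends only on $\mathcal X$. Indeed, no member crosses a line $t=\tau_l$, and a member earlier than $\tau_l$ has level at least $l+1$.

For these families,
$$j-i\le|\mathcal X|+Cm.\tag{6.5}$$
To see this, fix $l\in(i,j)$ and choose a member earlier than $\tau_l$ and outside $U_{l+1}$. There are three possibilities.

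- Its level is $l+1$.
- Its group at level $l+2$ does not contain $q$.
- That group contains $q$ and has more than eight cells. Its parent then has $\Delta\ge1$ in the proof of Lemma 4.2.

These occur at most $m$, $|\mathcal X|$ and $2m+2$ times, respectively.

*Step 2: crossing a gap.* For $i\ge0$, let $\mathcal G_i$ be generated by $g$ on $B(q,2\rho_{i+1})$. Suppose $\Xi\in L^r$ is blind in $B(q,\delta/100)$, where $\delta\ge\rho_i$. Take a cutoff $\chi$ for that ball, and let $\psi_p$ be the image under $T_\chi$ of the point mass at $p\in U_{i+1}$. Put
$$W_p=\tfrac12:\!I(\psi_p)^{\otimes2}\!:\,,\qquad\widetilde W_p=\nu^{-1}\Gamma(T_\chi)w_p\quad\text{for a site }p.$$
The second chaos component of $w_p$ is $\frac12\nu:\!I(\iota_p)^{\otimes2}\!:$. The higher components contribute at most $C\rho_{K+1}^3\delta^{-6}$ to $\widetilde W_p$. Since $\psi_p$ is smooth in $p$,
$$\|W_q\|_{\bar r}\le C\delta^{-3},\qquad\|W_p-W_q\|_{\bar r}+\|\widetilde W_p-W_q\|_{\bar r}\le C\delta^{-4}\rho_{i+1}.\tag{6.6}$$

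Define
$$\mathsf T\Xi=E[\widetilde W_p\Xi\mid\mathcal G_i],\qquad\mathsf R\Xi=\mathsf T\Xi-E[W_q\Xi].$$
Both are blind in $B(q,2\rho_{i+1})$, because $\widetilde W_p\Xi$ is blind there and $\mathcal G_i$ contains the noise in that ball. We claim that
$$\|\mathsf T\Xi\|_{\bar r}\le C\delta^{-3}\|\Xi\|_r,\qquad\|\mathsf R\Xi\|_{\bar r}\le C\delta^{-3}(\rho_{i+1}/\delta)\|\Xi\|_r.\tag{6.7}$$

By (4.4) and (6.6), it suffices to show that the two Gaussian spaces involved have correlation at most $C\rho_{i+1}/\delta$. A kernel $\psi$ generating $\mathcal G_i$ is supported in the strip $t_q<t<t_q+4\rho_{i+1}^2$. It is backward caloric for $|x-x_q|>2\rho_{i+1}$. By the local energy inequality, its $L^2$ norm on $|x-x_q|>\delta/400$ is at most $C(\rho_{i+1}/\delta)\|\psi\|_2$. By interior estimates, a function backward caloric in $B(q,\delta/200)\cap\{t>t_q\}$ satisfies the same bound on the rest of the strip. This proves (6.7).

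*Step 3: the expansion.* We show by induction that
$$E[X\Phi Z_j]=\sum E[X\Xi]\qquad\text{for }\mathcal G_j\text{-measurable }X.\tag{6.8}$$
Each $\Xi$ in the sum is created at some stage $j'\le j$ and is blind in a ball $B(q,\delta/100)$ with $\delta\ge\rho_{j'}$. At stage $0$, take $\Xi=\Phi$ and $\delta=1$.

Consider a term of (6.4) with $i\ge0$. The variable $Xw_p\Pi$ is $\mathcal G_i$-measurable, so $\Phi Z_i$ may be replaced by the sum of the $\Xi$ created up to stage $i$. Since $p$ is the last root, $X\Pi$ is invariant under the shifts $\iota_p-T_\chi\iota_p$. Thus (4.3) and Lemma 4.3 give
$$E[Xw_p\Pi\,\Xi]=\nu E[X\Pi\,\mathsf T\Xi]=\nu E[XR\,\mathsf T\Xi].$$
The new variable is $\nu\sum_{\rm roots}R\,\mathsf T\Xi$, with the $\delta$ of its family. When $i=-1$, integration over $\zeta_p$ simply replaces $w_p\Phi$ by $\nu\Phi$ times a constant matrix of size at most $C\|\mu\|_\infty^2$, and we apply Lemma 4.3 in the same way. This proves (6.8).

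Now take for $X$ the Wick square of $I(f)$, and let $f$ concentrate at $q$. We get $H_j=2\sum E[W_q\Xi]$.

Starting from the most recent operator $\mathsf T$, write $\mathsf T=\mathsf R+E[W_q\,\cdot\,]$, and stop the first time the second term is chosen. The sum over everything earlier is then $\frac12H_i$. This gives the identity in (6.2).

Thus a chain is a sequence of families $\mathcal X_1,\dots,\mathcal X_\ell$, with levels $i_\lambda<j_\lambda\le i_{\lambda+1}$ and distances $\delta_1>\dots>\delta_\ell$. Its coefficient is
$$X_{\mathfrak c}=\nu^\ell\sum_{\rm roots}E\big[W_qR_\ell\,\mathsf R(R_{\ell-1}\cdots\mathsf R(R_1))\big],\tag{6.9}$$
and $i(\mathfrak c)=i_1$, $j(\mathfrak c)=j_\ell$. If we never stop, the expression ends with $\Phi$ and has an extra factor $2$. In that case we put $i(\mathfrak c)=-1$.

Set $|\mathfrak c|=j(\mathfrak c)-i(\mathfrak c)+\sum|\mathcal X_\lambda|$ and
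$$\pi_{\mathfrak c}=C_L^m\varepsilon^{m-1}L^{\alpha|\mathfrak c|}\prod_\lambda L^{-5|\mathcal X_\lambda|/2}\prod_{\lambda<\ell}L^{-(i_{\lambda+1}-j_\lambda)}.$$
When $\Phi$ is present, it counts as one more member, and a gap separating it from $\mathcal X_1$ contributes $L^{-i_1}$.

Lemma 4.2(a) and (6.5) give the summability in (6.2). Indeed, the exponent of $L^{|\mathcal X_\lambda|}$ is at most $2-\frac52+\frac15+2\alpha<0$. The bound $X_{\mathfrak c}\prec\pi_{\mathfrak c}\varepsilon$ follows from (6.7) and Lemmas 4.2(b) and 4.3.

*Step 4: the divergence structure.* Let $\partial$ be the derivative with respect to the noise in the direction of a point mass $e$ at $q$. It is defined as a limit of sources concentrating at $q$. Then
$$2E[W_q\Xi][e,e]=E[I(\psi_qe)\,\partial\Xi]=E[\partial^2\Xi].$$
Moreover, $\partial R_\lambda=D_{\phi e}R_\lambda$ and $\partial\mathsf R=\partial\mathsf T=\mathsf T\partial$.

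Let $\{\cdots\}_\lambda$ denote (6.9) with $W_q$ omitted and every $\mathsf R$ to the left of $R_\lambda$ replaced by $\mathsf T$. We display only the differentiated factors. Put $Y=\sum_\lambda\{D_{\phi^2e}R_\lambda\}_\lambda$. Leibniz's rule gives
$$\begin{aligned}2X_{\mathfrak c}[e,e]-D_eY={}&\sum_\lambda\{\mathcal C_\phi R_\lambda\}_\lambda+\sum_{\lambda\ne\lambda'}\{D_{\phi e}R_\lambda,D_{\phi e}R_{\lambda'}\}_{\lambda\wedge\lambda'}\\&-\sum_{\lambda\ne\lambda'}\{D_{\phi^2e}R_\lambda,D_eR_{\lambda'}\}_\lambda.\end{aligned}\tag{6.10}$$

On the members of $\mathcal X_\lambda$ we have $|\phi|\le C\delta_\lambda^{-1}$ and $\operatorname{Lip}\phi\le C\delta_\lambda^{-2}$. By (5.1) and Lemma 4.2(c), the operators $D_e$, $D_{\phi e}$, $D_{\phi^2e}$ and $\mathcal C_\phi$ therefore cost $C_L^mL^{|\mathcal X_\lambda|/2}$ times
$$\delta_\lambda^{-1/2},\qquad\delta_\lambda^{-3/2},\qquad\delta_\lambda^{-5/2},\qquad\delta_\lambda^{-3},$$
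respectively. Omitting $W_q$ saves a factor $\delta_\ell^{-3}$.

Hence each term $\{\cdots\}_\lambda$ in (6.10), or in $\rho_i^{-1/2}Y$, carries a spare factor
$$\frac{\delta_\ell}{\delta_\lambda}\le\prod_{\lambda\le\lambda'<\ell}\frac{\rho_{i_{\lambda'+1}+1}}{\delta_{\lambda'}}.$$
By (6.7), this pays for replacing $\mathsf R$ with $\mathsf T$. The same applies to the formula with one derivative and the weight $I(\psi_qe)$.

A member marked by a first derivative contributes $N^{1/2}$ in place of $\varepsilon$. A member marked by $\mathcal C_\phi$ contributes $\varepsilon^{-1/2}N$. By (5.2) and Theorem 5.1, the averaged $L^{r^2}$ norm of $N$ is at most $C_LL^{\alpha|\mathfrak c|}\mathfrak b_{\mathfrak c}$. This proves (6.3) for $d=0$, after polarization in $e$. Further caloric derivatives are covered by the last assertion of Lemma 4.3. ∎

From here on, $C$ may depend on $L$. Write $\langle H\rangle=(1+|H|^2)^{1/2}$.

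**Corollary 6.2.**

(a) *$|H_j-H_{j-1}|\le C\varepsilon\langle H_{j-1}\rangle$ for $j\ge1$.*

(b) *Let $\widetilde H$ solve (6.2) for another array with $|\widetilde X_{\mathfrak c}|\le\pi_{\mathfrak c}\varepsilon$. Then*
$$|\widetilde H_j-H_j|\le\langle H_j\rangle\sum_{j(\mathfrak c)\le j}L^{2\alpha(j-i(\mathfrak c))}|\widetilde X_{\mathfrak c}-X_{\mathfrak c}|.$$

(c) *Let $j\ge1$, $q'\in U_{j+1}$ and $\tau_j\le\tau\le\tau_{j-1}$, and put $g'=G(\eta1_{t_q<t<t_{q'}})$. Then*
$$|EH^\tau(q',v+g')-H_j(q,v)|\le C\varepsilon\langle H_j(q,v)\rangle.$$

*Proof.* Part (a) follows by induction, since it implies $\langle H_i\rangle\le L^{\alpha|j-i|}\langle H_j\rangle$. For (b), subtract the two recursions and apply the discrete Gronwall inequality.

For (c), apply the expansion to $b1_{t\ge\tau}$. This leaves $H_0,\dots,H_{j-1}$ unchanged, so (a) gives the result when $q'=q$. Moving $q$ to $q'$ replaces the final weight $W_q$ in (6.9) by $W_{q'}$. By (6.6), the resulting change is at most $C\varepsilon\sum\pi_{\mathfrak c}L^{j(\mathfrak c)-j}\langle H_{i(\mathfrak c)}\rangle$. ∎

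## 7. Itô fields

In this section $u$ is an Itô field started from zero at time $s_0$. We assume that $A$ is a simple process, that is, a finite sum of indicators of rectangles times random matrices. Put $A_s(p)=E[A(p)\mid\mathcal F_s]$. Let $v_s$ be the caloric extension of $u_s$ to times after $s$.

Fix $k\ge4$. A level $k$ cell $Q$ is *admissible* if $2\rho_k^2\le t_Q-s_0\le5\rho_{k-1}^2$. We write $\mathbf E$ for expectation combined with averaging over a point of the cell under consideration, and $\|\cdot\|$ for the corresponding $L^2$ norm.

For $l\ge k$, put
$$\gamma_l(p)^2=E\int_{s_0\vee(t_p-\rho_l^2)}^{t_p}\frac{(t_p-s)^{1/2}}{\rho_l}\,d[A_\cdot(p)]_s.$$
Since $A$ is bounded, $\sum_l\gamma_l(p)^2\le C$. Let $\gamma_l^2$ be the integral of $\gamma_l(p)^2$ over $s_0<t_p<s_0+6\rho_{k-1}^2$ against the weight $\rho_k^{-3}(1+|x_p-x_Q|/\rho_k)^{-2}$. Then $\sum_l\gamma_l^2\le C$.

Also put
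$$z_l(p)=v_{t_p-\rho_l^2}(p),\qquad g_l(p)=\rho_l^{1/2}\operatorname{Lip}\big(v_{t_p-\rho_l^2};B(p,\rho_l/2)\big).$$
Suppose $B(c,\rho)\subset B(p,\rho_l/2)$, and let $\Delta_s=v_s-v_{t_p-\rho_l^2}$. Then
$$\sup_{t_p-\rho_l^2\le s\le t_c-4\rho^2}\Big(\rho_l^{-1/2}|\Delta_s(c)|+\rho^{1/2}\operatorname{Lip}(\Delta_s;B(c,\rho))\Big)\tag{7.1}$$
has bounded exponential moments of every order, conditionally on $\mathcal F_{t_p-\rho_l^2}$. Indeed, by Sobolev embedding it is dominated by the maximum of a Hilbert space valued martingale with bounded quadratic variation.

Let $\mathfrak C$ be the smallest constant such that
$$\sum_{l\ge k}\mathbf E\big[e^{g_l}P_l\beta_l(p,z_l)\big]\le\mathfrak C\|\beta\|_{\mathcal C}\tag{7.2}$$
for all admissible cells and all nonnegative sequences $\beta$ that vanish above level $K+1$. It is finite because there are finitely many terms. We bound it uniformly in Proposition 7.2.

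Consider the following data.

- The point $q=(t,x)$ ranges over a level $k$ cell beginning between $s_0+\rho_k^2$ and $s_0+5\rho_{k-1}^2$.
- The levels satisfy $k\le i<j\le i+D$.
- There are $m$ cells $J$ at fixed positions relative to $q$, with $|c_J-q|\le\rho_i$, $\varrho_J\ge\rho_j\vee2\rho_J$, and levels $k_J\le i+D$.
- Their corners stay in a fixed union of at most six admissible cells.

Given a sequence $\beta$ as in (7.2), let $\mathfrak b$ be the sum in (6.1), and define $\prec$ as before. All functionals are evaluated at $v_t$. Put $s_l=t-\rho_l^2$, $E_l=E[\,\cdot\mid\mathcal F_{s_l}]$, and $\theta=L^{-1/200}$.

**Lemma 7.1.** *There is a sequence $\mathfrak m_j$, depending on $\beta$ and the six cells but not on the other data, with*
$$\sum_j\mathfrak m_j\le C(1+\mathfrak C)\|\beta\|_{\mathcal C},\qquad\mathfrak m_{j\pm1}\le L^\alpha\mathfrak m_j,\qquad\mathbf E\mathfrak b\le CmL^{4\alpha D}\mathfrak m_j,$$
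*and with the following properties. Let $X\prec\mathfrak b^{1/2}$ be a smooth function of finitely many values of $v$, with bounded derivatives. Put $\Omega=Cm^5L^{D/20}$.*

(a) *For $l\ge k$, $\|X-E_lX\|\le\Omega L^{-(l-j)^+}\mathfrak m_j^{1/2}$.*

(b) *If $X=\operatorname{div}Y$ with $\rho_i^{-1/2}Y\prec\mathfrak b^{1/2}$, then for every random field $\Gamma(q)$ with $|\Gamma|\le1$,*
$$|\mathbf E[\Gamma X]|\le\Omega\,\mathfrak m_j^{1/2}\Big(\theta^{j-k}+\sum_{l\ge k}\theta^{|j-l|}\big(\gamma_l+\|E_{l+1}\Gamma-E_l\Gamma\|\big)\Big).$$

*Proof.* Let $\mathfrak B_{l,l'}$ be the sum over the six cells of $\mathbf E[e^{g_l}P_l\beta_{l'}(p,z_l)]$. Define
$$\mathfrak m_j=L^{-\alpha|j-k|}\|\beta\|_{\mathcal C}+\sum_{k\le l\le l'}L^{-\alpha(|j-l|+l'-l)}\mathfrak B_{l,l'}.$$
Summability follows by applying (7.2) to the shifted sequences $(\beta_{l+d})_l$.

Let $g$ be the field generated on $[s,t]$ by an independent Gaussian noise with a deterministic covariance $A'$, where $(2\Lambda)^{-1}\le A'\le2\Lambda$. Put
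$$\Psi_s(v,A')=EX(v+g),\qquad\hat{\mathfrak b}_l=\sup_{s_l\le s\le t}\ \sup_{A'}E_g\,\mathfrak b(v_s+g).$$
We claim that
$$\mathbf E\hat{\mathfrak b}_l\le CmL^{4\alpha(D+(j-l)^+)}\mathfrak m_j.\tag{7.3}$$

Treat each $J$ separately. If $l<j_J$ and $s\in[s_l,s_{l+1}]$, then (4.1) replaces $P_{j_J}$ by $P_l$ at a cost $CL^{\alpha(j_J-l)}$. For $s\ge s_{j_J}$, the slow variation of $P_{j_J}\beta$ suffices.

Now put $l'=(l\wedge j_J)-2$ and condition at time $t_J-\rho_{l'}^2$. By (7.1), what remains is at most $C\mathfrak B_{l',k_J}$. If $l'<k$, start instead from time $s_0$, which gives $C\|\beta\|_{\mathcal C}$. Summing over the time intervals proves (7.3).

*Derivatives of $\Psi$.* Let $h_p=G(\cdot-p)$ and $\sigma=t-t_p$. After time $t$, the function $h_p$ equals $Gf$ for a source $f$ supported in $[t_p,t]$ with $\|f\|_2^2\le C\sigma^{-3/2}$. A derivative along $h_p$ can therefore be placed either on the Gaussian noise or on $X$.

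Put $\mathsf k(p)=\sigma^{-3/4}\wedge\|h_p\|$, with the seminorm (4.6). For $d\le4$, $s\ge s_l$, and points $p_1,\dots,p_d$ with times in $(s,t)$,
$$|D_{h_{p_1}}\cdots D_{h_{p_d}}\Psi_s(v_s,A')|\le C\hat{\mathfrak b}_l^{1/2}\,\mathsf k(p_1)\cdots\mathsf k(p_d).\tag{7.4}$$
The Gaussian bound for the heat kernel, applied to each $J$, gives
$$\int\mathsf k(p)^2\Big(1+\frac{|x_p-x|}{\rho_k}\Big)^2dx_p\le Cm\,\frac{\log^2(2+\sigma/\rho_j^2)}{\sigma+\rho_j^2}.\tag{7.5}$$

Put $N_s=\Psi_s(v_s,A_s)$. For $l\ge j$, apply Itô's formula to $\Psi_s(v_s,A_{s_l})$ on $[s_l,t]$. By (7.4) and (7.5),
$$\|X-N_{s_l}\|\le CmL^{-(l-j)}(\mathbf E\hat{\mathfrak b}_l)^{1/2}.\tag{7.6}$$
This proves (a); for $l<j$ use the bound on $\|X\|$.

*A gain at coarse scales.* Now let $X=\operatorname{div}Y$, $l<i$ and $s\in[s_l,s_{l+1}]$. Let $f$ be the multiple of the indicator of $B(q,\rho_{l+1})\cap\{t_p<t\}$ for which $Gf(q)=1$. Then
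$$\|f\|_2\le C\rho_l^{-1/2},\qquad|1-Gf|\le C\rho_i/\rho_l\quad\text{on }B(q,2\rho_i).$$
Write $D_e=D_{eGf}+D_{e(1-Gf)}$. Place the first derivative on the noise and the second on $Y$. This improves (7.4) by the factor $C\sqrt m\,L^{(j-i)/2-(i-l)/2}$.

Interpolating with (7.4), we find that for every $l$ and $s\in[s_l,s_{l+1}]$, the bound (7.4) holds with the additional factor
$$\Theta_l=C\sqrt m\,L^{(2D-(j-l)^+)/100}.$$
Together with (7.3) and (7.6), this gives
$$\|N_{s_k}\|\le\Omega\theta^{j-k}\mathfrak m_j^{1/2},\qquad\|N_{s_{l+1}}-N_{s_l}\|\le\Omega\theta^{|j-l|}\mathfrak m_j^{1/2}.\tag{7.7}$$

*The drift of $N$.* The process $N$ is a smooth function of a finite-dimensional martingale and of its predicted remaining covariance. That covariance plus the bracket of the martingale is itself a martingale. Hence the usual second order term cancels in Itô's formula.

Let $\Psi_p=\frac12D_{h_p}^2\Psi$ be the derivative of $\Psi$ with respect to $A'(p)$. The remaining drift consists of the terms
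$$\int D\Psi_p\,d[v,A_\cdot(p)]\,dp\qquad\text{and}\qquad\tfrac12\iint\Psi_{pp'}\,d[A_\cdot(p),A_\cdot(p')]\,dp\,dp'.$$
At a jump, $\Psi_{pp'}$ is evaluated at an intermediate covariance, for which our bounds still hold.

Apply the Kunita–Watanabe inequality on $[s_l,s_{l+1}]$ with the weights $\omega_s(p)=(t_p-s)^{1/2}/\rho_l$. In the second term, use
$$2|d[A(p),A(p')]|\le\frac{\omega(p)}{\omega(p')}\,d[A(p)]+\frac{\omega(p')}{\omega(p)}\,d[A(p')].$$
The singularity of $1/\omega$ is integrable both in $s$ and in $t_p$. Since $A$ is bounded, the energy inequality for increasing processes gives $E(\int\omega\,d[A(p)])^2\le C\gamma_l(p)^2$.

By (7.4) and (7.5), the expected variation of the drift on $[s_l,s_{l+1}]$ is therefore at most
$$Cm(1+|j-l|)^3\,\Theta_l\,(E\hat{\mathfrak b}_l)^{1/2}\int_{s_l<t_p<t}\mathsf k(p)^2\gamma_l(p)\,dp.$$
By Cauchy–Schwarz and (7.5), its average over $q$ is at most $\Omega\theta^{|j-l|}\mathfrak m_j^{1/2}\gamma_l$.

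Finally, write $X=N_{s_k}+\sum_l\delta_l$, where $\delta_l=N_{s_{l+1}}-N_{s_l}$. We have
$$E[\Gamma\delta_l]=E[(E_{l+1}\Gamma-E_l\Gamma)\delta_l]+E[E_l\Gamma\,E_l\delta_l].$$
Part (b) follows from (7.7) and the drift bound. ∎

The proof of (a) also shows that every chain, with no restriction on $i(\mathfrak c)$, satisfies
$$\|X_{\mathfrak c}-E_lX_{\mathfrak c}\|\le Cm\pi_{\mathfrak c}\varepsilon L^{-(l-j(\mathfrak c))^+}\qquad(l\ge k).\tag{7.8}$$

**Proposition 7.2.** *We have $\mathfrak C\le C$.*

*Proof.* Let $\|\beta\|_{\mathcal C}\le1$. The term $l=k$ in (7.2) is bounded, because $u$ starts from zero.

Let $c_l(p,\cdot)$ be the average of $P_l\beta_{l+1}$ over the level $l+1$ subcell containing $p$. Then $c_l\le C$ and $\|c\|_{\mathcal C}\le C$. By (7.1), applied to pairs of points in one subcell,
$$\mathbf E\big[e^{g_{l+1}}P_{l+1}\beta_{l+1}(p,z_{l+1})\big]\le C\,\mathbf E\big[e^{g_l/2}c_l(p,z_l)\big].$$
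Use $e^{g/2}\le\delta e^g+\delta^{-1}$ with $\delta$ small. It then suffices to prove
$$\sum_l\mathbf Ec_l(p,z_l)\le C\sqrt{1+\mathfrak C},\tag{7.9}$$
since this gives $\mathfrak C\le\frac12\mathfrak C+C\sqrt{1+\mathfrak C}$.

Let $\mathsf G_l$ be convolution with the Gaussian law that $z_{l+1}-z_l$ would have if $A$ were the identity. Define $f_l=c_l+\mathsf G_lf_{l+1}$ by downward induction, and put
$$c_l'=\mathsf G_lf_{l+1}^2-(\mathsf G_lf_{l+1})^2.$$
The average of $f_l$ over any level $l+1$ cell is at most $C$.

We check that $\|c'\|_{\mathcal C}\le C$. Start the Gaussian walk $(y_j)_{j\ge l}$ with these transitions from the law $P_l(z,\cdot)$. Each $y_j$ has a density comparable to the initial one. Orthogonality of martingale increments gives
$$\sum_{j\ge l}Ec_j'(y_j)\le E\Big(\sum_{j\ge l}c_j(y_j)\Big)^2\le C\sum_{j\ge l}P_l(c_jf_j)(z).$$
Average over $p$, recalling that $c_j$ is constant on level $j+1$ subcells. This proves the bound.

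Gaussian integration by parts, and the Jensen argument used for (5.10), also give
$$\rho_j^d|\nabla^df_j|^2\le CP_j(c_j+c_j')\qquad(1\le d\le7).\tag{7.10}$$

Now
$$\sum_{l\ge k}c_l(z_l)=f_k(z_k)+\sum_{j>k}\big(f_j(z_j)-\mathsf G_{j-1}f_j(z_{j-1})\big),$$
and $\mathbf Ef_k(z_k)\le C$. By Itô's formula, the term of index $j$ has mean
$$\tfrac12\int_{\rho_j^2}^{\rho_{j-1}^2}\mathbf E\big[\Gamma_\sigma:\nabla^2f_{j,\sigma}(v_{t_p-\sigma}(p))\big]\,\sigma^{-1/2}d\sigma.$$
Here $f_{j,\sigma}$ is a Gaussian average of $f_j$ with variance at most $C\rho_j$, and
$$\Gamma_\sigma=\sigma^{1/2}\int\big(A(t_p-\sigma,y)-\mathrm{Id}\big)G(\sigma,x_p-y)^2dy.$$

This multiplier is bounded. With $q=(t_p-\sigma,x_p)$, it satisfies $\|E_{l+1}\Gamma_\sigma-E_l\Gamma_\sigma\|\le C\gamma_l$. By (7.10), Lemma 7.1(b) applies to $X=\rho_j\nabla^2f_{j,\sigma}(v(p))$. We take $i=j-1$, one cell of level $j+1$ with corner $p$, and the sequence whose term of index $j+1$ is $C(c_j+c_j')$. Summing over $j$ and using Cauchy–Schwarz gives (7.9). ∎

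## 8. Main estimate

**Theorem 8.1.** *For every Itô field and every $1\le j^*<K$,*
$$E\int_{[0,1]\times\mathbb T}\langle H_{j^*}(q,v_{t_q})\rangle^4\,dq\le C.$$
*The constant is independent of $j^*$, $K$, $b$ and the field.*

*Proof.* By approximation and Fatou's lemma, we may assume that $A$ is simple. Put $f=\log\langle H_{j^*}(q,v_{t_q})\rangle$.

Let $Q$ have level $k\ge4$, and let $s\ge0$ satisfy $2\rho_k^2\le t_Q-s\le3\rho_{k-1}^2$. With $\jmath=(k-3)\wedge j^*$, define
$$\hat f(Q,s)=\log\big\langle H^{t_Q+\rho_\jmath^2}((s,x_Q),v_s)\big\rangle.$$
We first prove
$$\mathbf E\big[\,|f-\hat f(Q,s)|\ \big|\ \mathcal F_s\big]\le C\sqrt\varepsilon.\tag{8.1}$$

Condition on $\mathcal F_s$ and subtract $v_s$ from $u$. This replaces $b(p,z)$ by $b(p,z+v_s(p))$ and changes the phase in $\Phi$. All our hypotheses are preserved. We may therefore assume that $u_s=0$ and use Section 7 with $s_0=s$.

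By Theorem 5.1 and Proposition 7.2, $\sum\mathfrak m_j\le C\varepsilon^2$. Enlarging $\mathfrak m$, we may also assume that $\mathfrak m_k\ge\varepsilon^2$.

*Coarse levels.* Let $g$ be generated on $[s,t_q]$ either by the noise of $u$ or by $\eta$. For $j(\mathfrak c)\le\jmath$, the heat kernel bounds give $E\|g\|_{\mathfrak c}^2\le CmL^{-2(k-j(\mathfrak c))}$.

Since $X_{\mathfrak c}\prec\pi_{\mathfrak c}\varepsilon$, the sum in Corollary 6.2(b) for the pair $v=0$, $v=g$ has expectation at most $C\varepsilon$. Use this for both choices of $g$, and then use Corollary 6.2(a) and (c). We obtain
$$\mathbf E|\log\langle H_{k\wedge j^*}\rangle-\hat f|\le C\varepsilon.\tag{8.2}$$

*Fine levels.* Put $\Psi(H)=\big(1+(\log\langle H\rangle-\hat f)^2\big)^{1/2}-1$. Then $|\nabla^d\Psi|\le C\langle H\rangle^{-d}$ for $d=1,2$. For $k<j\le j^*$, Taylor's formula and Corollary 6.2(a) give
$$\Psi(H_j)-\Psi(H_{j-1})=\sum_{j(\mathfrak c)=j}\Gamma_{\mathfrak c}\cdot X_{\mathfrak c}+O\Big(\Big(\sum_{j(\mathfrak c)=j}L^{\alpha|\mathfrak c|}|X_{\mathfrak c}|\Big)^2\Big).$$
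Here $\Gamma_{\mathfrak c}=\nabla\Psi(H_{j-1})\otimes H_{i(\mathfrak c)}$ is bounded by $CL^{\alpha|\mathfrak c|}$.

By (6.2), the chains with $i(\mathfrak c)<k$ contribute at most $C\varepsilon\theta^{j-k}$. For the other chains use (6.3). The quadratic term has mean at most $C\mathfrak m_j$. The terms $X'_{\mathfrak c}$ have total mean at most $C\mathfrak m_j/\varepsilon$.

It remains to treat the divergences. Since $\mathfrak b_{\mathfrak c}\le\varepsilon^2$, we have $\operatorname{div}Y_{\mathfrak c}\prec2\pi_{\mathfrak c}\mathfrak b_{\mathfrak c}^{1/2}$.

Compare $\Gamma_{\mathfrak c}$ with the $\mathcal F_{s_l}$-measurable multiplier built from the array $(E_lX_{\mathfrak c'})$. Corollary 6.2(b), Lemma 7.1(a) and (7.8) give
$$\begin{aligned}\|\Gamma_{\mathfrak c}-E_l\Gamma_{\mathfrak c}\|&\le CL^{\alpha|\mathfrak c|}\sum_{j'\le j}L^{3\alpha(j-j')-(l-j')^+}\mathfrak m_j^{1/2}\\&\le CL^{\alpha|\mathfrak c|+4\alpha|j-l|}\mathfrak m_j^{1/2}.\end{aligned}$$
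For chains with $i(\mathfrak c')<k$, we used $\varepsilon^2\le L^{\alpha(j-i(\mathfrak c'))}\mathfrak m_j$.

By Lemma 7.1(b) and (6.2), the divergences contribute at most
$$C\mathfrak m_j^{1/2}\Big(\theta^{j-k}+\mathfrak m_j^{1/2}+\sum_l\theta^{|j-l|}\gamma_l\Big).$$
Summing all these bounds over $j$ and adding (8.2), we get $\mathbf E\Psi(H_{j^*})\le C\varepsilon$. Jensen's inequality now gives (8.1).

*Exponential integrability.* We use the John–Nirenberg inequality in the following form [6, Chapter VI]. Suppose a right-continuous closed martingale $f_\vartheta$ has jumps at most $\delta$ and satisfies $E[|f_\infty-f_\vartheta|\mid\mathcal H_\vartheta]\le\delta$ for all $\vartheta$. Then
$$E[e^{|f_\infty-f_0|/C\delta}\mid\mathcal H_0]\le2.$$

Fix a cell $Q_{k_0}$ of level $k_0\ge4$ that begins after time $2\rho_{k_0}^2$. Choose $q$ uniformly in it, independently of $u$. Let $Q_k$ be the subcell of level $k$ containing $q$, and put $t_k=t_{Q_k}-2\rho_k^2$.

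Build a filtration $\mathcal H$ starting from $\mathcal F_{t_{k_0}}$. At stage $k>k_0$, first reveal $Q_k$, and then reveal $\mathcal F_s$ as $s$ runs from $t_{k-1}$ to $t_k$.

The process $\hat f(Q_k,s)$ is continuous during each stage. By Corollary 6.2(a) and (c), it jumps by at most $C\varepsilon$ between stages. By (8.1), the martingale closed by $f$ stays within $C\sqrt\varepsilon$ of it. So the inequality applies with $\delta=C\sqrt\varepsilon$.

Corollary 6.2(a) also gives $f_0\le1+C\varepsilon k_0$. Hence $\mathbf Ee^{4f}\le Ce^{C\varepsilon k_0}$ on $Q_{k_0}$.

Finally, partition $(0,1)\times\mathbb T$ into such cells, with those of level $k_0$ having total volume at most $C\rho_{k_0}^2$. Summing over the cells completes the proof. ∎

## 9. Uniqueness

*Proof of Theorem 2.3.* After time $1$, set $b=0$ and $A=a_0$. Let $V(t,u)$ be the expectation of $\Phi$ for the equation with covariance $a'$, started from $u$ at time $t$. The Gaussian evolution on $[1,6]$ multiplies characteristic functions by known positive factors and maps trigonometric polynomials bijectively to themselves. It therefore suffices to bound $EV(1,u_1)-V(0,u_0)$.

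*Step 1: removing the lattice.* Start the field from a given function at time $\tau$. Under $Z_{\{t\ge\tau\}}\,dP$, its laws are tight as $K\to\infty$, by the sub-Gaussian bound and Kolmogorov's criterion.

The integral of the noise against a smooth function $\psi$ is a martingale along lattice times. By the definition of $w_p$, its predictable quadratic variation is
$$\int\psi\cdot a_0\psi+\nu\sum_p\psi(p)\cdot b(p,u(p))\psi(p)+o(1).$$
Every limit thus solves the martingale problem for $a'$. That problem is well posed, because $(a')^{1/2}$ is Lipschitz in $z$. So the lattice expectations converge boundedly to $V(\tau,\cdot)$.

The matrix $H^\tau(q)$ is an integral of these expectations against a fixed Gaussian weight, and hence it converges too. We keep the notation $H^\tau$ for the limit.

Let $\Delta=\rho_k^2$, and let $\tau(q)$ be the first multiple of $\Delta$ after $t_q$. For $j>k$, the set where $\rho_j^2<\tau(q)-t_q\le\rho_{j-1}^2$ has volume at most $L^{-2(j-1-k)}$. Corollary 6.2(c), Theorem 8.1, Cauchy–Schwarz and Fatou's lemma give
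$$E\int_{[0,1]\times\mathbb T}|H^{\tau(q)}(q,v_{t_q})|^2dq\le C.\tag{9.1}$$

*Step 2: one time step.* In this step, the constants in $O(\cdot)$ may depend on $b$. Let $S_s$ be the heat semigroup and put
$$\|h\|_*=\|(1-\partial_x^2)^{-1/8}h\|_{L^{28}}.$$
Then $\|S_sh\|_\infty\le Cs^{-1/7}\|h\|_*$.

Consider the first three derivatives of the solution with respect to its initial value. Burkholder's and Gronwall's inequalities bound their moments, after an elapsed time $s$, by multiples of $s^{-1/7}$, $s^{1/4-2/7}$ and $s^{1/4-3/7}$. The integrals involved converge because $6/7<1$. Hence the first three derivatives of $V$ are bounded with respect to $\|\cdot\|_*$.

The stochastic convolution of an Itô field over a time $\Delta$ has $\|\cdot\|_*$ moments of order $\Delta^{3/8}$. Let $t$ be a multiple of $\Delta$. For $t\le t_q<t+\Delta$, put $\sigma=t+\Delta-t_q$ and
$$\widehat H(q)=D^2V(t+\Delta,S_\Delta u_t)[S_\sigma\delta_{x_q},S_\sigma\delta_{x_q}].$$
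Taylor's formula gives
$$E[V(t+\Delta,u_{t+\Delta})\mid\mathcal F_t]=V(t+\Delta,S_\Delta u_t)+\tfrac12\int E[A(q)\mid\mathcal F_t]:\widehat H(q)\,dq+O(\Delta^{9/8}).$$

The same formula for the smooth equation restarted from $u_t$ has $V(t,u_t)$ on the left. Both fields stay within $O(\Delta^{1/4})$ of the heat flow of $u_t$, in $L^2$. Subtracting the two formulas gives
$$E[V(t+\Delta,u_{t+\Delta})-V(t,u_t)]=\tfrac12E\int\mathsf m(q):\widehat H(q)\,dq+O(\Delta^{9/8}).\tag{9.2}$$
Here $\mathsf m$ is bounded and differs from $A(q)-a'(q,u(q))$ by $O(\Delta^{1/4})$ in $L^2$.

We next replace $\widehat H$ by $H^{t+\Delta}$. For fixed $t_q$, their difference is $B[S_\sigma\delta_x,S_\sigma\delta_x]$, where $B$ is a bilinear form with $E\|B\|=O(\Delta^{3/8})$. For a spatial white noise $\zeta$ and a function $|\psi|\le1$,
$$\Big|\int\psi(x)B[S_\sigma\delta_x,S_\sigma\delta_x]\,dx\Big|=\big|E_\zeta B[S_\sigma(\psi\zeta),S_\sigma\zeta]\big|\le C\sigma^{-1/4}\|B\|.$$
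So the replacement costs another $O(\Delta^{9/8})$.

Sum (9.2) over the $1/\Delta$ steps, apply Cauchy–Schwarz with (9.1), and let $\Delta\to0$. ∎

*Proof of Theorem 2.2.* Take two solutions with the same initial value, and fix $t\le1$. Continue both after time $t$ with covariance $a_0$. They are then Itô fields with $A=a_0+b(q,u(q))$, where $b=(a-a_0)1_{[0,t]}$.

Choose smooth, symmetric, compactly supported $b_N$ with $|b_N|\le\varepsilon$ that converge to $b$ in $L^2$ of the sum of the two occupation measures. By Theorem 2.3, the characteristic functions of both fields at time $1$ are limits of the same sequence. They are therefore equal. Undoing the Gaussian evolution shows that the laws at time $t$ agree.

This holds for every starting time and every initial value. Regular conditional laws of a solution are again solutions, so the usual induction [17, Section 6.2] identifies all finite-dimensional distributions. ∎

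*Proof of Theorem 2.1.* For bounded $a$ that is continuous in $z$, and $f=0$, existence follows by the usual approximation and tightness argument; see [8]. Girsanov's theorem adds a drift with $\sigma^{-1}f$ bounded.

For uniqueness, it suffices to identify the law up to the time when $t\vee\|u_t\|_\infty$ reaches $R$. Girsanov's theorem removes the drift up to that time, with a density that is a function of the path. We may therefore take $f=0$.

Fix $\bar u\in C(\mathbb T;\mathbb R^n)$, and let $\pi$ be the projection of $\mathbb R^n$ onto the ball of radius $\delta$. Put
$$a_0(t,x)=a(t\wedge R,x,\bar u(x)),\qquad\tilde a(t,x,z)=a\big(t\wedge R,x,\bar u(x)+\pi(z-\bar u(x))\big).$$
For small $\delta$, equicontinuity gives $|\tilde a-a_0|\le\varepsilon$, with the $\varepsilon$ of Theorem 2.2 for this $a_0$. The martingale problem for $\tilde a$ is thus well posed. It agrees with the problem for $a$ while $t<R$ and $\|u_t-\bar u\|_\infty<\delta$.

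Countably many such balls cover $C(\mathbb T;\mathbb R^n)$. The localization theorem for martingale problems ([17, Section 6.6], or [7, Section 4.6] for Polish state spaces) completes the proof. ∎

## References

[1] E. Alòs, A decomposition formula for option prices in the Heston model and applications to option pricing approximation. Finance Stoch. 16 (2012) 403–422.

[2] S.R. Athreya, R.F. Bass, M. Gordina and E.A. Perkins, Infinite dimensional stochastic differential equations of Ornstein–Uhlenbeck type. Stochastic Process. Appl. 116 (2006) 381–406.

[3] R.F. Bass and E.A. Perkins, On uniqueness in law for parabolic SPDEs and infinite-dimensional SDEs. Electron. J. Probab. 17 (2012), no. 36, 1–54.

[4] D.C. Brydges, Lectures on the renormalisation group. In: Statistical Mechanics, IAS/Park City Math. Ser. 16, Amer. Math. Soc., 2009.

[5] P. Cannarsa and G. Da Prato, Infinite-dimensional elliptic equations with Hölder-continuous coefficients. Adv. Differential Equations 1 (1996) 425–452.

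[6] C. Dellacherie and P.-A. Meyer, Probabilities and Potential B. North-Holland, 1982.

[7] S.N. Ethier and T.G. Kurtz, Markov Processes: Characterization and Convergence. Wiley, 1986.

[8] D. Gątarek and B. Gołdys, On weak solutions of stochastic equations in Hilbert spaces. Stochastics Stochastics Rep. 46 (1994) 41–51.

[9] Y. Han, Stochastic heat equation with nondegenerate Hölder diffusion coefficient: uniqueness below the three-fourth threshold. arXiv:2608.01279.

[10] Y. Han, Weak uniqueness for the stochastic heat equation with nondegenerate diffusion: the full Hölder regime. arXiv:2611.07310.

[11] S. Janson, Gaussian Hilbert Spaces. Cambridge University Press, 1997.

[12] H. Koch and D. Tataru, Well-posedness for the Navier–Stokes equations. Adv. Math. 157 (2001) 22–35.

[13] A. Kupiainen, Renormalization group and stochastic PDEs. Ann. Henri Poincaré 17 (2016) 497–535.

[14] P.-S. Li, J. Xiong and X. Yang, Pathwise uniqueness for the stochastic heat equation with a 3/4-Hölder diffusion coefficient. arXiv:2611.26544.

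[15] C. Mueller, L. Mytnik and E. Perkins, Nonuniqueness for a parabolic SPDE with $\frac34-\varepsilon$-Hölder diffusion coefficients. Ann. Probab. 42 (2014) 2032–2112.

[16] L. Mytnik and E. Perkins, Pathwise uniqueness for stochastic heat equations with Hölder continuous coefficients: the white noise case. Probab. Theory Related Fields 149 (2011) 1–96.

[17] D.W. Stroock and S.R.S. Varadhan, Multidimensional Diffusion Processes. Springer, 1979.

[18] J.B. Walsh, An introduction to stochastic partial differential equations. Lecture Notes in Math. 1180, Springer, 1986.

[19] L. Zambotti, An analytic approach to existence and uniqueness for martingale problems in infinite dimensions. Probab. Theory Related Fields 118 (2000) 147–168.
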